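\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\def\co{\colon\thinspace}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\hfk}{\widehat{HFK}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The rank of knot Floer homology does not bound the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g\ge1$, and let $r\ge9$ be odd. We show that there is a knot in $S^3$ of genus $g$ whose knot Floer homology has rank $r$. When $r=9$, every term strictly between the third-to-top term and the middle term vanishes. This follows from a general theorem: the knot Floer complex of any knot with unknotting number one can be stretched in the Alexander grading by an arbitrary integer factor, and the result is again the complex of a knot. We also find knots with no nontrivial L-space surgery whose knot Floer homology has rank at most one in every Alexander grading.
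\end{abstract}

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OSzKnot} and Rasmussen \cite{Ras} associate to a knot $K\subset S^3$ a finite dimensional vector space $\hfk(K)=\bigoplus_i\hfk(K,i)$, its knot Floer homology. The top term of this sum is well understood. The largest $i$ with $\hfk(K,i)\ne0$ is the genus $g(K)$ \cite{OSzGenus}, and this term has rank one exactly when $K$ is fibered \cite{Gh,NiFibred}.

Much less is known about how the top term constrains the terms below it. Sivek asked whether the next-to-top term is always at least as large as the top term \cite{BVV}. The answer is yes for L-space knots \cite{HW}, for fibered knots \cite{BVV}, for knots whose top term lies in one $\mathbb Z/2\mathbb Z$--grading \cite{NiNext}, and for some further classes \cite{BW,Zhu}. Under additional hypotheses the third-to-top term is nonzero as well \cite{Truong,Zhu}. One might hope that such results continue downwards, at least far enough to show that a knot of large genus has large knot Floer homology. Alternating knots and torus knots behave in this way. Moreover, $\rank\hfk(K)$, which is always odd, is $1$ only for the unknot \cite{OSzGenus} and $3$ only for the trefoils \cite{HW}.

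We show that this hope fails. From rank $9$ on, the genus and the rank are completely independent.

\begin{thm}\label{thm:Main}
For every integer $g\ge1$ and every odd integer $r\ge9$, there is a knot $K\subset S^3$ with
\[
g(K)=g,\qquad \rank\hfk(K)=r,\qquad \hfk(K,i)=0\ \text{ for } 1<|i|<g-2.
\]
When $g\ge2$, the knot is fibered. When $r=9$ and $g\ge3$, it satisfies
\[
\rank\hfk(K,i)=
\begin{cases}
1&\text{if } |i|\in\{0,\,g-2,\,g\},\\
2&\text{if } |i|=g-1,\\
0&\text{otherwise.}
\end{cases}
\]
\end{thm}

This settles which pairs (genus, rank) occur, except for ranks $5$ and $7$. We do not know whether the genus is bounded in those two cases.

Theorem~\ref{thm:Main} is a consequence of a result about all knots with unknotting number one. Let $\mathbb F=\mathbb Z/2\mathbb Z$, and let $C(K)$ be the knot Floer complex of $K$ over $\mathbb F[U,V]/(UV)$, with Maslov grading $M$ and Alexander grading $A$. For $s,\delta\in\mathbb Z$, the {\it box} $B(s,\delta)$ is the free complex with four generators and differential
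\[
\partial x=Uy_++Vy_-,\qquad \partial y_+=Vx',\qquad \partial y_-=Ux',
\]
where $A(x)=A(x')=s$, $A(y_\pm)=s\pm1$, and $M-A=\delta$ on all four generators. Let $T_{-1},T_0,T_1$ be the left-handed trefoil, the unknot and the right-handed trefoil. If $K$ has unknotting number one, it is known that
\begin{equation}\label{eq:Decomp}
C(K)\simeq C(T_\tau)\oplus\bigoplus_{k=1}^nB(s_k,\delta_k),\qquad \tau=\tau(K).
\end{equation}
See Section~\ref{sect:Prelim}. We prove that the boxes can be pulled apart.

\begin{thm}\label{thm:Stretch}
Let $K\subset S^3$ be a knot with unknotting number one, and write $C(K)$ as in (\ref{eq:Decomp}). Then there are a sign $\epsilon=\pm1$ and knots $K_m\subset S^3$, $m\in\mathbb Z$, such that $K_1=K$ and
\[
C(K_m)\simeq C(T_\tau)\oplus\bigoplus_{k=1}^nB\big(ms_k,\ \delta_k-\epsilon(m-1)s_k^2\big).
\]
In particular,
\[
\rank\hfk(K_m)=\rank\hfk(K),\qquad g(K_m)=|m|(g(K)-1)+1.
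\]
\end{thm}

There are two further consequences. The first is the analogue of Theorem~\ref{thm:Main} for the Thurston norm of closed manifolds.

\begin{cor}\label{cor:Closed}
For every $g\ge2$, there is a closed oriented $3$--manifold $Y$ with $H_1(Y)\cong\mathbb Z$, fibered over $S^1$ with fiber of genus $g$, such that $\rank\widehat{HF}(Y)=6$.
\end{cor}

Every term in the knot Floer homology of an L-space knot has rank at most one \cite{OSzLens}. The second consequence is that the converse is false, even up to mirroring.

\begin{cor}\label{cor:Thinly}
There are infinitely many knots $K\subset S^3$ with $\rank\hfk(K,i)\le1$ for all $i$, such that no nontrivial surgery on $K$ is an L-space.
\end{cor}

\begin{rem}
The knot $K_0$ in Theorem~\ref{thm:Stretch} has genus one, and each box of $K$ contributes one generator to $\hfk(K_0,1)$. So the total rank of $\hfk(K)$ is determined by $\tau$ and the top term of another knot.
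\end{rem}

\begin{rem}
The construction of the knots $K_m$ comes from the study of knots sharing a surgery. It goes back to Brakes \cite{Brakes} and was developed in \cite{AJLO,BM}. Piccirillo \cite{Pic} showed that this kind of construction applies to every knot with unknotting number one. Baker and Motegi \cite{BM} already found a twist family with Alexander polynomials $1-(t-2+t^{-1})(t^m+t^{-m})$. What is new here is the computation of the Floer homology. The use of an exact triangle to show that twisting preserves the rank follows Hedden and Watson \cite{HW}, in whose examples the genus does not change. Absolute gradings in the surgery formula were used by McCoy \cite{McCoy} to compare knots with a common surgery.
\end{rem}

Section~\ref{sect:Prelim} states the facts about knot Floer homology that we need. Theorem~\ref{thm:Stretch} is proved in Section~\ref{sect:Stretch}. Theorem~\ref{thm:Main} and the two corollaries are proved in Section~\ref{sect:Main}.

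All Floer homology groups have coefficients in $\mathbb F$. We write $u(K)$ for the unknotting number of $K$, $\Delta_K$ for its symmetrized Alexander polynomial, and $S^3_p(K)$ for the result of $p$--surgery on $K$.

\section{Preliminaries on knot Floer homology}\label{sect:Prelim}

The differential of $C(K)$ counts a holomorphic disk in a doubly pointed Heegaard diagram with weight $U^{n_w}V^{n_z}$. The variables $U$ and $V$ have bidegrees $(M,A)=(-2,-1)$ and $(0,1)$. Setting $U=V=0$ gives a complex with homology $\hfk(K)$. Setting only $V=0$ gives $CFK^-(K)$, whose homology has the form
\[
\mathbb F[U]\oplus\bigoplus_{k=1}^N\mathbb F[U]/(U^{n_k}),\qquad n_k\ge1.
\]
The {\it torsion order} $\Ord(K)$ is the largest $n_k$, or $0$ if $N=0$. Alishahi and Eftekhary \cite{AE} proved that
\begin{equation}\label{eq:OrdU}
\Ord(K)\le u(K).
\end{equation}
The rank of $\hfk(K)$ is $1+2N$, and the rank of $H_*(CFK^-(K)/U^2)$ is $2+2\sum_k\min\{n_k,2\}$. Hence
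\begin{equation}\label{eq:OrdTest}
\Ord(K)\le1\iff\rank H_*(CFK^-(K)/U^2)=\rank\hfk(K)+1.
\end{equation}

The invariant $\tau$ vanishes on slice knots. If $K_-$ is obtained from $K_+$ by changing a positive crossing, then \cite{OSzTau}
\begin{equation}\label{eq:Tau}
0\le\tau(K_+)-\tau(K_-)\le1.
\end{equation}

The next theorem is a special case of \cite[Lemma~2.8]{CZZ}, which extends \cite[Lemma~7]{Pet}. It is also stated in \cite[Section~3]{Zhu}.

\begin{thm}\label{thm:Boxes}
If $\Ord(K)\le1$ and $|\tau(K)|\le1$, then there is a bigraded homotopy equivalence of the form (\ref{eq:Decomp}).
\end{thm}

For such a knot, let $\mathcal B(K)$ be the multiset of the pairs $(s_k,\delta_k)$. It is determined by $\tau(K)$ and the bigraded group $\hfk(K)$. By the symmetry of knot Floer homology, it is invariant under $(s,\delta)\mapsto(-s,\delta)$. Every $(s,\delta)\in\mathcal B(K)$ satisfies $|s|\le g(K)-1$, and
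\begin{equation}\label{eq:Mod4}
\rank\hfk(K)\equiv2|\tau(K)|+1\pmod4.
\end{equation}

Let $J$ be any knot in a closed oriented $3$--manifold $Y$, not necessarily null-homologous. Counting disks with $n_w=n_z=0$ in an admissible doubly pointed diagram defines a group $\hfk(Y,J)$. This is the sutured Floer homology of the exterior of $J$ with two meridional sutures \cite{Juh}. The surgery exact triangle for sutured Floer homology \cite[Section~4]{GW} specializes as follows.

\begin{thm}\label{thm:Triangle}
Let $c$ be a framed knot in $Y\setminus J$, and let $Y_m$ be the result of $m$--surgery on $c$. There is an exact triangle
\[
\cdots\to\hfk(Y,J)\to\hfk(Y_m,J)\to\hfk(Y_{m+1},J)\to\hfk(Y,J)\to\cdots.
\]
The map $\hfk(Y_m,J)\to\hfk(Y_{m+1},J)$ counts holomorphic triangles with $n_w=n_z=0$ in an admissible doubly pointed triple diagram for the surgery.
\end{thm}

Finally, we recall the integer surgery formula \cite{OSzIntSurg}. Let $\widehat A_s$ be the part of $C(K)$ in Alexander grading $s$, and let $\widehat B=C(K)/(U,V-1)$, so that $H_*(\widehat B)\cong\mathbb F$. There are maps
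\[
v_s,h_s\co\widehat A_s\to\widehat B.
\]
The map $v_s$ sets $U=0$ and $V=1$. The map $h_s$ sets $U=1$ and $V=0$, then applies a homotopy equivalence $C(K)/(U-1,V)\to\widehat B$.

For $p\ge1$ there is an identification $\spinc(S^3_p(K))\cong\mathbb Z/p\mathbb Z$. Under it, conjugation is $i\mapsto-i$, and the Poincar\'e dual of a suitably oriented meridian acts by $i\mapsto i+1$. The group $\widehat{HF}(S^3_p(K),i)$ is the homology of the mapping cone of
\begin{equation}\label{eq:Cone}
\bigoplus_{s\equiv i}\widehat A_s\longrightarrow\bigoplus_{s\equiv i}\widehat B_s.
\end{equation}
Here each $\widehat B_s$ is a copy of $\widehat B$, and $\widehat A_s$ maps to $\widehat B_s$ by $v_s$ and to $\widehat B_{s+p}$ by $h_s$. An element of $\widehat A_s$ with Maslov grading $M$ has absolute grading $M+f_p(s)$, where
\begin{equation}\label{eq:f}
f_p(s)=\frac{(2s-p)^2-p}{4p}=\frac{s^2}p-s+\frac{p-1}4.
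\end{equation}
For the zero surgery, $\widehat{HF}(S^3_0(K),s)$ is the homology of the mapping cone of $v_s+h_s\co\widehat A_s\to\widehat B$.

\section{Stretching a knot with unknotting number one}\label{sect:Stretch}

Let $Z=S^1\times S^2$. We call a knot in $Z$ a {\it core} if it is isotopic to $S^1\times\{\text{point}\}$. Any integral surgery on a core gives $S^3$, and the dual knot is the unknot.

Let $R=S^1\times a$, where $a\subset S^2$ is an arc, and write $\partial R=\gamma_1\cup\gamma_2$. Let $D$ be a small meridian disk of $\gamma_2$, so that $D\cap R$ is a radius of $D$. Let $b$ be an embedded band which joins $\gamma_1$ to $\partial D\setminus R$ and meets $R\cup D$ only in its two ends. Define
\[
L_1=\gamma_1\,\#_b\,\partial D,\qquad L_2=\gamma_2.
\]
We call the link $L=L_1\cup L_2$ a {\it clasped pair}. It is obtained from $\gamma_1\cup\gamma_2$ by pushing a finger of $\gamma_1$ along $b$ and through $\gamma_2$. Thus each component, taken by itself, is a core. The definition is symmetric in the two components: sliding the clasp to the other end of $b$ presents $L$ as the result of pushing a finger of $\gamma_2$ along the same arc and through $\gamma_1$.

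\begin{lem}\label{lem:Unknotting}
Surgery on $L_2$ with the framing given by $R$ turns $L_1$ into a knot with unknotting number at most one. Every knot with unknotting number one arises in this way from some clasped pair.
\end{lem}
\begin{proof}
A knot $K$ differs from the unknot by a crossing change exactly when
\begin{equation}\label{eq:BandSum}
K=O\,\#_b\,\partial D',
\end{equation}
where $O$ is an unknot, $D'$ is a disk meeting $O$ transversely in one point, and the band $b$ meets $O\cup D'$ only in its ends.

After the surgery in the statement, $R$ is capped off to a disk $D'$ with boundary $\gamma_1$, which meets $\partial D$ once. The curve $O=\partial D$ is isotopic to the dual knot, so it is unknotted. Hence $L_1$ has the form (\ref{eq:BandSum}).

Conversely, suppose that $K$ is given by (\ref{eq:BandSum}). Let $c$ be a zero-framed parallel copy of $O$. We choose it so that the thin annulus between $O$ and $c$ meets $b$ only along $O$, and meets $D'$ in one arc. Zero surgery on $c$ gives $Z$, and the dual knot $\gamma_2$ is a core. The thin annulus is capped off to a meridian disk $D$ of $\gamma_2$ with $\partial D=O$. The part of $D'$ outside a neighborhood of $c$ extends to an annulus $R$ from $\gamma_1=\partial D'$ to $\gamma_2$. Since $\gamma_2$ is a core, $R=S^1\times a$ for a suitable product structure on $Z$. So $K\cup\gamma_2$ is a clasped pair. Surgery on $\gamma_2$ with the framing given by $R$ undoes the surgery on $c$.
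\end{proof}

Fix a clasped pair $L$, and let $X$ be its exterior.

\begin{lem}\label{lem:Surface}
There is a connected oriented surface $S\subset X$ of genus one whose boundary consists of a longitude $\lambda_1$ of $L_1$ and a longitude $\lambda_2$ of $L_2$. The framing $\lambda_2$ differs by $\pm1$ from the framing given by $R$.
\end{lem}
\begin{proof}
The union $R\cup b\cup D$ is an immersed annulus with boundary $L$, whose only singularity is the clasp $R\cap D$. Its intersection with $X$ is an immersed twice-punctured annulus with one double arc. On each component of $\partial X$, its boundary consists of a longitude and a meridian meeting once. The longitude of $L_2$ is the one given by $R$.

Let $S$ be the result of oriented cut-and-paste along the double arc. Then $\chi(S)=-2$, and on each torus the longitude and the meridian merge into one curve. The two preimages of the double arc do not separate the twice-punctured annulus, so $S$ is connected.
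\end{proof}

Orient $L$ as the boundary of $S$, and let $\mu_1,\mu_2$ be the oriented meridians. The two components of $L$ meet $\{\text{point}\}\times S^2$ with intersection numbers $1$ and $-1$, in some order. Hence
\begin{equation}\label{eq:Homology}
[\mu_1]=[\mu_2],\qquad[\lambda_1]+[\lambda_2]=0\qquad\text{in }H_1(X).
\end{equation}
Let $J_m\subset S^3$ be the image of $L_1$ after surgery on $L_2$ with slope $m\mu_2+\lambda_2$. Let $J'_l\subset S^3$ be the image of $L_2$ after surgery on $L_1$ with slope $l\mu_1+\lambda_1$. Capping off $S$ shows that
\begin{equation}\label{eq:GenusOne}
g(J_0)\le1,\qquad g(J'_0)\le1.
\end{equation}
By (\ref{eq:Homology}), the Seifert longitude of $J_m$ is $\lambda_1-m\mu_1$, and that of $J'_l$ is $\lambda_2-l\mu_2$. Performing both surgeries, we get an orientation-preserving homeomorphism
\begin{equation}\label{eq:Dual}
S^3_{m+l}(J_m)\cong S^3_{m+l}(J'_l)
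\end{equation}
which identifies the homology classes of the two meridians.

\begin{prop}\label{prop:Constant}
For all $m\in\mathbb Z$ we have $\Ord(J_m)\le1$ and $|\tau(J_m)|\le1$. Both $\rank\hfk(J_m)$ and $\tau(J_m)$ are independent of $m$. The same statements hold for the family $J'_l$.
\end{prop}
\begin{proof}
By symmetry it is enough to treat $J_m$. A core in $Z$ has a genus one doubly pointed diagram in which $\alpha$ and $\beta$ are disjoint parallel curves, with one basepoint in each complementary annulus. This diagram is admissible and has no generators, so $\hfk(Z,L_1)=0$. By Theorem~\ref{thm:Triangle}, applied with $c=L_2$, the triangle map
\[
\hfk(J_m)\to\hfk(J_{m+1})
\]
is an isomorphism of ungraded vector spaces. So the rank is constant.

In the same triple diagram, count the triangles with $n_z=0$ and $n_w\le1$, with weight $U^{n_w}$. The count is finite by admissibility, and it defines an $\mathbb F[U]$--linear chain map
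\[
CFK^-(J_m)/U^2\to CFK^-(J_{m+1})/U^2.
\]
This map is a quasi-isomorphism modulo $U$, so it is a quasi-isomorphism by the five lemma. By (\ref{eq:OrdTest}), the condition $\Ord(J_m)\le1$ does not depend on $m$. It holds for one value of $m$ by Lemma~\ref{lem:Unknotting} and (\ref{eq:OrdU}).

In $Z\setminus(\gamma_1\cup\gamma_2)$, the curve $\partial D$ is isotopic to a meridian of $\gamma_1$. So every integral surgery on $\gamma_2$ turns $\gamma_1\cup\partial D$ into a Hopf link, whose linking number $\kappa=\pm1$ does not depend on the surgery. The knot $J_m$ is a band sum of this Hopf link. Changing one crossing of sign $\kappa$ turns $J_m$ into a band sum of the two-component unlink, which is a slice knot. By (\ref{eq:Tau}), $\tau(J_m)\in\{0,\kappa\}$. Now (\ref{eq:Mod4}) shows that $\tau(J_m)$ is determined by the rank, which is constant.
\end{proof}

Theorem~\ref{thm:Boxes} therefore applies to every $J_m$ and $J'_l$. It remains to locate the boxes, and we will do so using (\ref{eq:Dual}). For a finite multiset $\mathcal B$ of elements of $\mathbb Z^2$, an integer $p\ge1$ and $i\in\mathbb Z/p\mathbb Z$, define the formal sum
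\[
E_{p,i}(\mathcal B)=\sum_{(s,\delta)\in\mathcal B,\ s\equiv i\ (\mathrm{mod}\ p)}q^{\,\delta+s^2/p}.
\]

\begin{lem}\label{lem:Compare}
Let $J,J'$ be knots with $\Ord\le1$ and $|\tau|\le1$, and let $p\ge1$. Suppose that an orientation-preserving homeomorphism $S^3_p(J)\to S^3_p(J')$ identifies the homology classes of the meridians. Then
\begin{align}
E_{p,i}(\mathcal B(J))&=E_{p,i}(\mathcal B(J'))\qquad\text{for } i\ne0,\label{eq:Ei}\\
E_{p,0}(\mathcal B(J))&=E_{p,0}(\mathcal B(J'))+\theta,\label{eq:E0}
\end{align}
where $\theta\in\mathbb Z[q,q^{-1}]$ depends only on $\tau(J)$ and $\tau(J')$.
\end{lem}
\begin{proof}
The box $B(s,\delta)$ is acyclic in every Alexander grading other than $s$. In grading $s$, its homology has basis $[x']$ and $[Uy_+]=[Vy_-]$, with Maslov gradings $\delta+s$ and $\delta+s-1$. The box becomes acyclic when we set $(U,V)=(0,1)$ or $(1,0)$, so $v_s$ and $h_s$ vanish on these two classes. On the summand $C(T_\tau)$, the maps induced on homology agree with those for the knot $T_\tau$, since $H_*(\widehat B)\cong\mathbb F$ has no nontrivial automorphism.

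It follows from (\ref{eq:Cone}) and (\ref{eq:f}) that, for $0\le i<p$, the Poincar\'e polynomial of $\widehat{HF}(S^3_p(J),i)$ is
\begin{equation}\label{eq:Poincare}
q^{(p-1)/4}(1+q^{-1})E_{p,i}(\mathcal B(J))+
\begin{cases}
q^{f_p(i)}&\text{if } i\ne0,\\
q^{(p-1)/4}P_{\tau(J)}(q)&\text{if } i=0.
\end{cases}
\end{equation}
Here $P_{-1}=2+q$, $P_0=1$ and $P_1=q^{-2}$ are the Poincar\'e polynomials of $H_*(\widehat A_0)$ for $T_{-1}$, $T_0$ and $T_1$.

Next we determine how the homeomorphism acts on Spin$^c$ structures. It identifies the meridians and commutes with conjugation, so it acts by $i\mapsto\pm i+i_0$ with $2i_0=0$ in $\mathbb Z/p\mathbb Z$. Note that
\[
f_p(s+p)\equiv f_p(s)\equiv f_p(-s)\pmod{2\mathbb Z}.
\]
By (\ref{eq:Poincare}), the group $\widehat{HF}(S^3_p(J),i)$ is supported in gradings $f_p(i)+\mathbb Z$. Since $P_\tau(-1)=1$, more than half of its rank lies in $f_p(i)+2\mathbb Z$. Hence the homeomorphism preserves $f_p(i)$ modulo $2\mathbb Z$. If $p$ is even, then
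\[
f_p(s+p/2)-f_p(s)=s-p/4,
\]
which cannot lie in $2\mathbb Z$ for two consecutive values of $s$. So $i_0=0$.

By the symmetry of $\mathcal B(J')$, we have $E_{p,-i}(\mathcal B(J'))=E_{p,i}(\mathcal B(J'))$. Comparing (\ref{eq:Poincare}) for $J$ and $J'$ now proves the lemma, with
\[
\theta=(P_{\tau(J')}-P_{\tau(J)})/(1+q^{-1}).\qedhere
\]
\end{proof}

For a finite multiset $\mathcal W$ of elements of $\mathbb Z^2$ and $m\in\mathbb Z$, define the multiset
\[
\mathcal W_m=\{(mj,\ \eta-mj^2)\mid(j,\eta)\in\mathcal W\}.
\]

\begin{prop}\label{prop:Boxes}
There is a finite multiset $\mathcal V$ such that $\mathcal B(J_m)=\mathcal V_m$ for all $m\in\mathbb Z$.
\end{prop}
\begin{proof}
Call a pair $(s,\delta)$ {\it central} if $s=0$. Let $\mathcal N(J)$ be the multiset of noncentral elements of $\mathcal B(J)$. Define $\mathcal W$ by requiring that
\[
\mathcal W_1=\mathcal N(J'_1).
\]
Then $\mathcal W$ has no central elements, and it is invariant under $(j,\eta)\mapsto(-j,\eta)$. If $p=m+l\ge1$, then $mj\equiv-lj\pmod p$, and
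\[
\eta-mj^2+\frac{(mj)^2}p=\eta-\frac{ml}p\,j^2
\]
is symmetric in $m$ and $l$. Therefore
\begin{equation}\label{eq:Sym}
E_{p,i}(\mathcal W_m)=E_{p,i}(\mathcal W_l)\qquad\text{for all } i,\text{ when } p=m+l\ge1.
\end{equation}
By (\ref{eq:Dual}) and Proposition~\ref{prop:Constant}, Lemma~\ref{lem:Compare} applies to $J_m$ and $J'_l$ whenever $p=m+l\ge1$, and $\theta$ is independent of $m$ and $l$.

We will use the following observation three times. Suppose that $\Sigma\subset\mathbb Z$ maps injectively to $\mathbb Z/p\mathbb Z$, and that the first coordinates of $\mathcal B$ lie in $\Sigma$. Then, for each $s\in\Sigma$, the sum $E_{p,s}(\mathcal B)$ determines the elements of $\mathcal B$ with first coordinate $s$.

\medskip\noindent{\it Step 1. $\mathcal N(J_m)=\mathcal W_m$ for all sufficiently large $m$.}

The knot $J_m$ is obtained from $J_0$ by $|m|$ full twists along a fixed unknot, namely the dual knot of the surgery on $L_2$. So its crossing number grows at most linearly, and there is a constant $N$ with $g(J_m)\le Nm$ for all $m\ge1$. Increasing $N$, we may also assume that $|j|\le N$ for all $(j,\eta)\in\mathcal W$.

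By (\ref{eq:GenusOne}), every element of $\mathcal B(J'_0)$ is central. Taking $l=0$ and $p=m\ge1$ in (\ref{eq:Ei}), we see that all first coordinates of $\mathcal B(J_m)$ are divisible by $m$. So the first coordinates of both $\mathcal B(J_m)$ and $\mathcal W_m$ lie in
\[
\Sigma=\{mj\mid -N\le j\le N\}.
\]
Now take $l=1$ and $p=m+1>2N$. Since $mj\equiv-j\pmod p$, the set $\Sigma$ maps injectively to $\mathbb Z/p\mathbb Z$. For $i\ne0$, (\ref{eq:Ei}) and (\ref{eq:Sym}) give
\[
E_{p,i}(\mathcal B(J_m))=E_{p,i}(\mathcal B(J'_1))=E_{p,i}(\mathcal W_1)=E_{p,i}(\mathcal W_m).
\]
The claim follows from the observation.

\medskip\noindent{\it Step 2. $\mathcal N(J'_l)=\mathcal W_l$ for all $l\ge1$.}

Fix $l$, and let $\Sigma$ consist of $0$ and the first coordinates of $\mathcal B(J'_l)$ and $\mathcal W_l$. Choose $m$ so large that Step~1 applies and $\Sigma$ maps injectively to $\mathbb Z/p\mathbb Z$, where $p=m+l$. For $i\ne0$ we have
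\[
E_{p,i}(\mathcal B(J'_l))=E_{p,i}(\mathcal B(J_m))=E_{p,i}(\mathcal W_m)=E_{p,i}(\mathcal W_l),
\]
and the claim follows as before.

\medskip\noindent{\it Step 3. The general case.}

Fix any $m\in\mathbb Z$, and let $\Sigma$ consist of $0$ and the first coordinates of $\mathcal B(J_m)$ and $\mathcal W_m$. Let $l\ge1$ be so large that $p=m+l$ is positive and $\Sigma$ maps injectively to $\mathbb Z/p\mathbb Z$. Let $\zeta_l$ be the sum of $q^\delta$ over the central elements $(0,\delta)$ of $\mathcal B(J'_l)$. By Lemma~\ref{lem:Compare}, Step~2 and (\ref{eq:Sym}),
\begin{align*}
E_{p,i}(\mathcal B(J_m))&=E_{p,i}(\mathcal W_m)\qquad\text{for } i\ne0,\\
E_{p,0}(\mathcal B(J_m))&=E_{p,0}(\mathcal W_m)+\zeta_l+\theta.
\end{align*}
We may assume that $l$ is also large enough for this argument to apply with $1$ in place of $m$. As $\mathcal W_1$ has no central elements, that case shows that
\[
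\zeta_l+\theta=\sum_{(0,\delta)\in\mathcal Z}q^\delta,
\]
where $\mathcal Z$ is the multiset of central elements of $\mathcal B(J_1)$. The observation now gives $\mathcal B(J_m)=\mathcal W_m\sqcup\mathcal Z$. Since $\mathcal Z_m=\mathcal Z$, we can take $\mathcal V=\mathcal W\sqcup\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Stretch}]
By Lemmas~\ref{lem:Unknotting} and~\ref{lem:Surface}, there is a clasped pair for which $K=J_\epsilon$ with $\epsilon=\pm1$. Let $K_m=J_{\epsilon m}$. By Proposition~\ref{prop:Constant}, Theorem~\ref{thm:Boxes} applies to $K_m$, and $\tau(K_m)=\tau(K)$. By Proposition~\ref{prop:Boxes}, we can list the elements of $\mathcal V$ as $(j_k,\eta_k)$ so that
\[
s_k=\epsilon j_k,\qquad\delta_k=\eta_k-\epsilon j_k^2.
\]
The elements of $\mathcal B(K_m)=\mathcal V_{\epsilon m}$ are then
\[
(\epsilon mj_k,\ \eta_k-\epsilon mj_k^2)=\big(ms_k,\ \delta_k-\epsilon(m-1)s_k^2\big).
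\]
This proves the formula for $C(K_m)$. If $g(K)\ge2$, then the largest $|s_k|$ is $g(K)-1$. If $g(K)=1$, then every $s_k$ is zero. In both cases the formula for $g(K_m)$ follows, because knot Floer homology detects the genus.
\end{proof}

\section{Proof of the main theorem}\label{sect:Main}

We first need a supply of knots to stretch.

\begin{lem}\label{lem:GenusTwo}
For every odd $r\ge9$, there is a knot $K$ with $u(K)=1$, $g(K)=2$, $\rank\hfk(K,2)=1$ and $\rank\hfk(K)=r$.
\end{lem}
\begin{proof}
The knots $8_{20}$ and $6_2$ have unknotting number one, and
\[
\Delta_{8_{20}}=t^2-2t+3-2t^{-1}+t^{-2},\qquad\Delta_{6_2}=-t^2+3t-3+3t^{-1}-t^{-2}.
\]
Both are quasi-alternating \cite{KnotInfo}, so the ranks of the terms in their knot Floer homology are the absolute values of these coefficients \cite{MO}. They settle the cases $r=9$ and $r=11$.

Let $K$ be one of these two knots, written as in (\ref{eq:BandSum}). Adding $k$ full twists to the band gives a knot $K(k)$ with $u(K(k))\le1$. The knots $K(k)$ and $K(k+1)$ differ by a crossing change whose oriented resolution is the Hopf link $O\cup\partial D'$. The knot Floer homology of the Hopf link has rank $4$ and is supported in Alexander gradings $-1,0,1$. So the skein exact sequence \cite[Section~10]{OSzKnot} gives
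\begin{equation}\label{eq:Skein}
\rank\hfk(K(k))\le\rank\hfk(K)+4|k|,
\end{equation}
and it shows that $\rank\hfk(K(k),i)=\rank\hfk(K,i)$ for $i\ge2$. Thus $K(k)$ has genus two, and its top term has rank one.

With a suitable choice of the direction of twisting, the skein relation gives
\[
\Delta_{K(k)}=\Delta_K+k(t-2+t^{-1}).
\]
Take $k\le0$ if $K=8_{20}$, and $k\ge0$ if $K=6_2$. The absolute values of the coefficients of $\Delta_{K(k)}$ then add up to $9+4|k|$ and $11+4|k|$, respectively. Hence equality holds in (\ref{eq:Skein}), and every odd $r\ge9$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $K$ be the knot of rank $r$ in Lemma~\ref{lem:GenusTwo}. In (\ref{eq:Decomp}) there is one box with $s_k=1$ and one with $s_k=-1$, and all other boxes have $s_k=0$. Apply Theorem~\ref{thm:Stretch} with $m=g-1$. The knot $K_m$ has genus $g$ and rank $r$. Two of its boxes have generators in Alexander gradings $\pm(g-2),\pm(g-1),\pm g$, and all other generators lie in gradings $-1,0,1$. If $g\ge2$, the top term has rank one, so $K_m$ is fibered \cite{Gh,NiFibred}. If $r=9$, then $\tau=0$ by (\ref{eq:Mod4}), and there are no other boxes. This gives the last assertion.
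\end{proof}

For the rest of the paper, $K_m$ denotes the family obtained from $K=8_{20}$. This knot is slice and quasi-alternating, so its two boxes have $\delta=0$. Hence
\begin{equation}\label{eq:Nine}
C(K_m)\simeq C(T_0)\oplus B\big(m,-\epsilon(m-1)\big)\oplus B\big(-m,-\epsilon(m-1)\big),
\end{equation}
and, taking the graded Euler characteristic,
\begin{equation}\label{eq:Alex}
\Delta_{K_m}(t)=1+(t-2+t^{-1})(t^m+t^{-m}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:Closed}]
Let $Y=S^3_0(K_{g-1})$. It is fibered with fiber of genus $g$. Consider the mapping cones of $v_s+h_s$ for $s\in\mathbb Z$. The summand $C(T_0)$ of (\ref{eq:Nine}) contributes $\widehat{HF}(S^1\times S^2)$, which has rank $2$. As in the proof of Lemma~\ref{lem:Compare}, each box contributes rank $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Thinly}]
For $m\ge4$, let $Q_m$ be the $(2,5)$--cable of $K_m$. By (\ref{eq:Alex}), its Alexander polynomial $\Delta_{K_m}(t^2)\Delta_{T_{2,5}}(t)$ equals
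\begin{multline*}
(t^2-t+1-t^{-1}+t^{-2})\\
+(t^{2m}+t^{-2m})(t^4-t^3-t^2+t+t^{-1}-t^{-2}-t^{-3}+t^{-4}).
\end{multline*}
This polynomial has exactly $21$ nonzero coefficients, each equal to $\pm1$. Their signs do not alternate, so no nontrivial surgery on $Q_m$ is an L-space \cite{OSzLens,OSzRat}. The knots $Q_m$ are distinct, so it remains to show that $\rank\hfk(Q_m)\le21$.

We use immersed curves \cite{HRW}. The multicurve of a knot lies in a cylinder with punctures along a vertical line, and $\rank\hfk$ is its minimal intersection number with this line. By (\ref{eq:Nine}), the multicurve of $K_m$ consists of the horizontal curve of the unknot and two figure-eight curves. Each figure-eight lies in a thin neighborhood of a vertical segment joining two adjacent punctures, and goes once around each end of the segment.

By \cite[Theorem~1]{HanW}, the multicurve of the $(2,5)$--cable is obtained as follows. Draw two copies of the multicurve side by side, stretch them vertically by a factor of $2$, shift one copy by $5$ units, and join the loose ends. Then slide all punctures horizontally onto one vertical line, carrying the curves along.

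The horizontal curve becomes the curve of $T_{2,5}$, which meets the line $5$ times. The two segments give four arcs. Each arc joins two punctures at distance $2$ and passes to one side of the puncture between them, so it meets the line only at its ends. A figure-eight around such an arc meets the line in $4$ points, two near each end. Hence $\rank\hfk(Q_m)\le5+4\cdot4=21$.
\end{proof}

\begin{rem}
The rank does not bound the concordance genus either. Let $m\ge2$. By (\ref{eq:Alex}),
\[
\Delta_{K_m}(e^{i\phi})=1-4(1-\cos\phi)\cos m\phi.
\]
The values at $\phi=k\pi/m$, $m/2\le k\le m$, alternate in sign. If $K'$ is concordant to $K_m$, the Fox--Milnor condition implies that $\Delta_{K'}\Delta_{K_m}\ge0$ on the unit circle. So $\Delta_{K'}$ has at least $\lfloor m/2\rfloor$ roots in the open upper half of the circle, and $g(K')\ge\lfloor m/2\rfloor$.
\end{rem}

\end{document}
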